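\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\A{{\mathbb A}}
\def\eps{\varepsilon}
\def\LP{\mathrm{LP}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Sharpness of the Cohn--Elkies bound]
{On the periodic packings that attain the Cohn--Elkies bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linear programming bound for sphere packings is conjectured to be sharp
only in dimensions $1$, $2$, $8$ and $24$. We prove this conjecture for
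periodic packings in every dimension $d\geq9$: the Leech lattice is the only
one that attains the bound. Together with known results in low dimensions,
this shows that a lattice can attain the bound only if $d\in\{1,2,8,24\}$.

The proof rests on the real zeroes that a positive, positive definite measure
forces on an optimal function and on its Fourier transform. The function is
only assumed to be continuous and integrable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Positive definite functions are the main tool for bounding the density of
sphere packings. The bounds they give are occasionally exact, and it is natural
to ask how often this can happen.

We need some notation. We write $k=d/2$ and
$\widehat f(\xi)=\int_{\R^d}f(x)e^{-2\pi i\scal{x,\xi}}\,dx$. For $r>0$, let
$\mathcal A(r)$ be the set of continuous integrable functions $f:\R^d\to\R$
such that
$$
\widehat f\geq0,\qquad \widehat f(0)>0,\qquad f(x)\leq0\ \text{ for }|x|\geq r,
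$$
and put $\LP(r)=\inf\{f(0)/\widehat f(0):f\in\mathcal A(r)\}$. Cohn and Elkies
\cite{CE} proved that a set with minimal distance $r$ has at most $\LP(r)$
points per unit volume. We call the set \emph{sharp} if equality holds. This
property is invariant under dilations, and a sharp set is a densest packing.

The lattice $\Z$ is sharp, and so are $E_8$ and the Leech lattice, by the work
of Viazovska \cite{Vi} and of Cohn, Kumar, Miller, Radchenko and Viazovska
\cite{CKMRV1}. The bound is conjectured not to be sharp in any other dimension
$d>2$ ({\it see e.g.} \cite{Li}). To our knowledge, the results in this
direction concern finitely many dimensions, each treated by its own
computation. No packing is sharp for $d=3,4,5$ (Li \cite{Li}) or for $d=6$
(de Courcy-Ireland, Dostert and Viazovska \cite{CDV}). The bound exceeds the
density of the best packings \emph{known} for $3\leq d\leq13$, $d\neq8$, and
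for $d=16,20,28,32$ \cite{CT,Li}. There is also numerical evidence for $d<180$
\cite{ACHLT}. The asymptotics of the bound are now known \cite{OAI}, but they
do not decide whether it is attained.

\medskip

Our main result (Theorem \ref{th:main}) is that \emph{the Leech lattice is, up
to similarity, the only sharp periodic set in dimensions $d\geq9$}. As a
consequence, a sharp lattice can exist only for $d=1,2,8,24$. We do not settle
the conjecture for non-periodic packings, nor for periodic packings other than
lattices in dimension $7$.

The starting point is the way Jaming, Matolcsi and R\'ev\'esz \cite{JMR}
produce extremals of the cone of positive positive definite functions.
Positivity on both sides of the Fourier transform forces real zeroes of even
order. Once there are enough of them, the principles of
Phragm\'en--Lindel\"of and of Hardy leave no freedom. The pair correlation of a
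packing is a positive positive definite measure. If the packing is sharp, an
optimal $f$ has double zeroes at its distances and $\widehat f$ has double
zeroes at its frequencies. We show that this is almost always too much to ask.
There are three steps.

--- The first is a uniqueness theorem for double zeroes, valid as soon as they
are denser than the square roots of the even integers. Its proof adapts the
method of Kulikov, Nazarov and Sodin \cite{KNS}.

--- The second shows that the distances and frequencies of every periodic set
are that dense, with the single exception of even unimodular lattices. Here
both kinds of positivity are used again, over the $p$-adic numbers.

--- The third deals with even unimodular lattices. It comes down to the
inequality $\lfloor d/24\rfloor+1\leq d/16$, which fails for exactly two
positive multiples of $8$, namely $8$ and $24$.

\medskip

After the preliminaries of Section \ref{sec:prelim}, these steps occupy
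Sections \ref{sec:unique}, \ref{sec:periodic} and \ref{sec:unimod}. The last
section lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic facts}

A periodic set will be written $P=\bigcup_{j=1}^N(v_j+\Lambda)$, where
$\Lambda$ is a lattice, the cosets are distinct and, after a translation,
$v_1=0$. Let $\varrho$ be its density and $\Lambda^*$ the dual lattice. Put
$$
\sigma(\xi)=\sum_{j=1}^Ne^{2\pi i\scal{\xi,v_j}},\qquad
S=\{\xi\in\Lambda^*:\sigma(\xi)\neq0\},
$$
$$
D=\{|x-y|^2:x,y\in P,\ x\neq y\},\qquad D^*=\{|\xi|^2:\xi\in S,\ \xi\neq0\}.
$$
Dilating $P$ by $s$ multiplies $D$ by $s^2$ and $D^*$ by $s^{-2}$. For a radial
$f$ we always write $f(x)=F(|x|^2)$ and $\widehat f(\xi)=F^*(|\xi|^2)$.

\begin{fact}[Optimal functions, \cite{CLS,KLM}]
The infimum $\LP(r)$ is attained in $\mathcal A(r)$.
\end{fact}

Averaging over rotations, we may take the optimal function radial. Its Fourier
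transform is integrable by Bochner's theorem. The infimum is unchanged if one
only allows Schwartz functions \cite{CLS}, but the optimal function is not known
to be one.

\begin{fact}[Forced zeroes, \cite{CE}]\label{fact:zeros}
If $P$ is sharp with minimal distance $r$, and $f\in\mathcal A(r)$ is radial and
optimal, then $F=0$ on $D$ and $F^*=0$ on $D^*$.
\end{fact}

Indeed, let $\beta\geq0$ be continuous, positive definite and compactly
supported, with $\beta(0)=1$, and let $f_\eps=f\beta(\eps\,\cdot)$. Poisson's
formula gives
$$
\frac1N\sum_{j,l}\sum_{\lambda\in\Lambda}f_\eps(v_j-v_l+\lambda)
=\frac{\varrho}{N^2}\sum_{\xi\in\Lambda^*}|\sigma(\xi)|^2\widehat{f_\eps}(\xi).
$$
The left side is $f(0)$ plus non-positive terms, and the right side is
$\varrho\widehat{f_\eps}(0)$ plus non-negative terms. As $\eps\to0$, the
equality $f(0)=\varrho\widehat f(0)$ forces each of these terms to tend to $0$.

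\subsection{Bessel functions and regularity}

\begin{lemma}\label{lem:reg}
Let $d\geq9$ and let $f$ be radial and continuous, with $f,\widehat f\in L^1$.
Then $F$ is of class $C^4$ on $(0,+\infty)$ and $|F^{(j)}(t)|\leq Ct^{-j}$ for
$0\leq j\leq4$. The same holds for $F^*$.
\end{lemma}

\begin{proof}
With $\mathcal J_\nu(z)=J_\nu(z)/z^\nu$, Fourier inversion reads
$$
F(t)=c\int_0^{+\infty}F^*(s)\,\mathcal J_{k-1}(2\pi\sqrt{ts})\,s^{k-1}\,ds .
$$
The $j$-th derivative of the kernel with respect to $t$ is
$(-2\pi^2s)^j\mathcal J_{k-1+j}(2\pi\sqrt{ts})$. For $j\leq4\leq k-\frac12$ we
have $|\mathcal J_{k-1+j}(z)|\leq C(1+z)^{-k-j+1/2}\leq Cz^{-2j}$. This
derivative is thus $O(t^{-j})$, uniformly in $s$.
\end{proof}

In view of the sign conditions, the zeroes in Fact \ref{fact:zeros} are
therefore at least double, except possibly for the zero of $F$ at $r^2$.

\section{Functions with too many double zeroes}\label{sec:unique}

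The \emph{gaps} of a discrete unbounded set $E\subset(0,+\infty)$ are the
intervals between its consecutive points. An interval is \emph{far} if it lies
beyond some fixed point. We call $E$ \emph{$2$-dense} if all far gaps have
length at most $2$. We call it \emph{strictly $2$-dense} if, moreover, there are
$\eta,\ell>0$ such that every far interval of length $\ell$ contains a gap with
length in $[\eta,2-\eta]$.

\begin{theorem}\label{th:unique}
Let $d\geq9$ and let $f$ be real, radial and continuous, with
$f,\widehat f\in L^1(\R^d)$. Let $E,E^*$ be $2$-dense sets, at least one of them
strictly. If $F=F'=0$ on $E$ and $F^*=(F^*)'=0$ on $E^*$, then $f=0$.
\end{theorem}

The scheme of the proof (Wirtinger's inequality, convexity, then
Phragm\'en--Lindel\"of) is that of \cite{KNS}, where simple zeroes on the line
are treated; {\it see also} \cite{Ad}. We need the sharp constant for double
zeroes, and we need to allow most gaps to have exactly the critical length. Both
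come from the following lemma.

\begin{lemma}\label{lem:wirt}
Let $E$ be $2$-dense. Let $w\in C_c^2(\R)$ be real, supported in a far interval,
and zero on $E$. Put $\mathcal E(w)=\sum_I|I|^{-1}(\int_Iw)^2$, the sum being
over the gaps. Then
$$
\|w''\|_2^2\geq\pi^4\bigl(\lambda\|w\|_2^2-2\mathcal E(w)\bigr)
$$
with $\lambda=1$. If $E$ is strictly $2$-dense, this holds with some
$\lambda>1$ depending only on $\eta$ and $\ell$.
\end{lemma}

\begin{proof}
Wirtinger's inequality for periodic functions gives, on each gap,
$\int_Iw^2-|I|^{-1}(\int_Iw)^2\leq(|I|/2\pi)^2\int_Iw'^2$. Hence
$$
\Delta:=\|w'\|_2^2-\pi^2\bigl(\|w\|_2^2-\mathcal E(w)\bigr)
\geq\sum_I\Bigl(1-\frac{|I|^2}4\Bigr)\int_Iw'^2\geq0 .
$$
An integration by parts shows that
$$
\|w''\|_2^2=\pi^4\|w\|_2^2-2\pi^4\mathcal E(w)+\|w''+\pi^2w\|_2^2+2\pi^2\Delta,
$$
which proves the first claim.

Now let $J$ have length $\ell$ and contain a gap $I$ with
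$\eta\leq|I|\leq2-\eta$. By variation of constants, $w=w_0+w_1$ on $J$, where
$w_0=A\cos\pi t+B\sin\pi t$ and
$\|w_1\|_{C^1(J)}\leq C\|w''+\pi^2w\|_{L^2(J)}$. Since
$\int_Iw_0'^2\geq c(A^2+B^2)$, we get
$$
\int_Jw^2\leq C\int_J(w''+\pi^2w)^2+C\int_Iw'^2 .
$$
Summing over consecutive intervals $J$ gives
$\|w\|_2^2\leq C(\|w''+\pi^2w\|_2^2+\Delta)$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
By symmetry we may assume that $E$ is strictly $2$-dense.

\smallskip\noindent\emph{Step 1. An auxiliary function.}
Each far interval of length $8$ contains four zeroes of $F$. Lemma
\ref{lem:reg} and Rolle's theorem thus give $|F^{(j)}(t)|\leq Ct^{-4}$ for
$t\geq1$ and $j\leq4$. Integrating by parts between two points of $E$,
$$
\int F'^2\,t^{k+3}\,dt=-\int F\,\bigl(F''t^{k+3}+(k+3)F't^{k+2}\bigr)\,dt
\leq C\|f\|_1 .
$$
Let $g=\scal{x,\nabla f}+kf$. Then $g(x)=G(|x|^2)$ with
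$G=2t^{1-k/2}(t^{k/2}F)'$, and
$\widehat g=-\scal{\xi,\nabla\widehat f}-k\widehat f$. The function $g$ is
bounded, and the above estimates show that $(1+|x|^2)g\in L^2$. Moreover
\begin{equation}\label{eq:mean}
G=0\text{ on }E,\qquad\int_It^{k/2-1}G(t)\,dt=0\ \text{ for every gap $I$ of $E$.}
\end{equation}
The same statements hold for $\widehat g$ and $E^*$. In particular $g$ and
$\widehat g$ belong to the Sobolev space $H^2$. It is enough to prove that
$g=0$, for then $t^{k/2}F$ is constant, hence zero.

\smallskip\noindent\emph{Step 2. A local inequality.}
Let $\gamma(x)=e^{-\pi|x|^2}$, let $V(u,\cdot)$ be the Fourier transform of
$\psi=g\,\gamma(\cdot-u)$, and let $p(u)=\int|V(u,\xi)|^2d\xi$. Let $\lambda>1$
be given by Lemma \ref{lem:wirt} for $E$. We claim that, for every
$\lambda_1<\lambda$, there are $c,C>0$ with
\begin{equation}\label{eq:local}
\int|\xi|^4|V(u,\xi)|^2\,d\xi\geq\lambda_1|u|^4p(u)-Ce^{-c|u|^2}.
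\end{equation}

Fix a small $\delta>0$. We may assume that $u=Re_1$ with $R$ large. Let $\chi$
be a standard cutoff function, equal to $1$ on $B(u,\delta R)$ and supported in
$B(u,2\delta R)$. Then $\|(1-\chi)\psi\|_{H^2}\leq Ce^{-cR^2}$. On each line
parallel to $e_1$, regard $\chi\psi$ as a function $w$ of $t=|x|^2$. It vanishes
on $E$. On its support we have
$$
x_1=R(1+O(\delta)),\qquad dt=2x_1\,dx_1,\qquad
\partial_1^2=4x_1^2\partial_t^2+2\partial_t .
$$
As $\|w'\|_2^2\leq\|w\|_2\|w''\|_2$, it follows that
$$
\int|\partial_1^2(\chi\psi)|^2\,dx_1\geq\frac{16R^4}{2R}
\Bigl((1-O(\delta))\|w''\|_2^2-O(\delta)\|w\|_2^2\Bigr),
$$
while $\|w\|_2^2/2R=(1+O(\delta))\int|\chi\psi|^2dx_1$.

Let us estimate $\mathcal E(w)$. On a gap where $\chi=1$, we have
$w=t^{k/2-1}G\omega$ with $\omega=t^{1-k/2}\gamma(x-u)$, and
$\omega'/\omega=O(\delta)$. By \eqref{eq:mean}, this gap contributes
$O(\delta^2)\int_Iw^2$. Any other gap contributes at most $\int_Iw^2$ and lies
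outside $B(u,\delta R/2)$. After integration over all lines, these gaps thus
contribute $O(e^{-cR^2})$. Lemma \ref{lem:wirt} now yields
$$
\|\partial_1^2\psi\|_2^2\geq16\pi^4R^4(\lambda-O(\delta))\|\psi\|_2^2-Ce^{-cR^2},
$$
where the constant in $O(\delta)$ does not depend on $\delta$. Plancherel's
theorem gives \eqref{eq:local}.

Since $\widehat\gamma=\gamma$, replacing $g$ by $\widehat g$ exchanges the roles
of $u$ and $\xi$ in $|V|$. So \eqref{eq:local} also holds with $u$ and $\xi$
exchanged and with any $\lambda_2<1$ in place of $\lambda_1$. We choose these
numbers so that $\kappa=\lambda_1\lambda_2>1$.

\smallskip\noindent\emph{Step 3. Gaussian decay.}
By Step 1, the non-increasing functions
$$
A(T)=\iint(|u|^4-T)_+|V|^2,\qquad A^*(T)=\iint(|\xi|^4-T)_+|V|^2
$$
are finite. Subtract $Tp(u)$ from both sides of \eqref{eq:local} and integrate
over the set $\lambda_1|u|^4>T$. This, and the symmetric argument, give
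$$
A^*(T)\geq\lambda_1A(T/\lambda_1)-Ce^{-c\sqrt T},\qquad
A(T)\geq\lambda_2A^*(T/\lambda_2)-Ce^{-c\sqrt T}.
$$
Therefore $A(T)\geq A(\kappa T)\geq\kappa A(T)-Ce^{-c\sqrt T}$, so that $A$ and
$A^*$ are $O(e^{-c\sqrt T})$. As $p=g^2*\gamma^2$, we obtain
$\int_{|x|>R}g^2\leq Ce^{-cR^2}$, and the same for $\widehat g$. Both functions
then have a bounded gradient, so both are $O(e^{-c|x|^2})$ for some $c>0$.

\smallskip\noindent\emph{Step 4. Conclusion.}
Assume that $g\neq0$. Let $a$ be the supremum of those $a'$ for which
$g=O(e^{-\pi a'|x|^2})$, and define $b$ likewise for $\widehat g$. Both are
positive, and both are finite by Hardy's uncertainty principle. For $b'<b$,
Fourier inversion shows that $G$ is entire and that
$|G(z^2)|\leq Ce^{\pi(\im z)^2/b'}$.

Fix $0<\vartheta<\pi/2$ and put $B=\pi\sin^2(\vartheta/2)/(b'\cos\vartheta)$.
The function $G(t)e^{-Bt}$ is bounded on the rays $\arg t=\pm\vartheta$, hence
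between them by the Phragm\'en--Lindel\"of principle. The map
$t\mapsto t^\nu$, with $\nu=\pi/2\vartheta$, sends this sector onto a
half-plane. If $t_j$ are the positive zeroes of $G$, we thus have
$$
|G(t)|\leq Ce^{Bt}\prod_j\left|\frac{t^\nu-t_j^\nu}{t^\nu+t_j^\nu}\right|
\qquad(t>0).
$$
By \eqref{eq:mean}, $G$ vanishes at the ends of each gap and also inside it. A
far interval $J$ thus contains at least $|J|-4$ zeroes. All the factors are at
most $1$, so a comparison with Riemann sums gives
$$
\limsup_{t\to+\infty}\frac{\log|G(t)|}t
\leq B+\int_0^{+\infty}\log\left|\frac{1-s^\nu}{1+s^\nu}\right|ds
=B-\pi\tan\vartheta .
$$
In terms of $s=\tan(\vartheta/2)$, this says that
$$
a\geq\frac{2s-s^2/b}{1-s^2}\qquad\text{for all }0<s<1 .
$$
If $b\geq1$, letting $s\to1$ contradicts the finiteness of $a$. So $b<1$, and
the choice $s=b$ gives $a>b$. In the same way $b>a$, which is absurd.
\end{proof}

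\section{Distances and frequencies of periodic sets}\label{sec:periodic}

\begin{theorem}\label{th:periodic}
Let $d\geq9$. Every periodic set $P\subset\R^d$ has a dilate for which one of
the following holds:
\begin{enumerate}
\item[(a)] both $D$ and $D^*$ contain a $2$-dense set, and one of these two sets
is strictly $2$-dense;
\item[(b)] $P$ is an even unimodular lattice.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}

A lattice is \emph{rational} if its Gram matrix is. We use two known results on
the values of $Q(x)=|x|^2$.

\begin{fact}[Bentkus and G\"otze \cite{BG}]\label{fact:irr}
If $d\geq9$ and no dilate of $\Lambda$ is rational, then the lengths of the gaps
of $Q(\Lambda)$ tend to $0$.
\end{fact}

\begin{fact}[Local-global principle, \cite{Wa,CO}]\label{fact:local}
Let $d\geq5$, let $\Lambda$ be rational and let $v\in\Lambda\otimes\Q$. The
rationals that belong to $Q(v+\Lambda\otimes\Z_p)$ for every prime $p$ form a
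discrete periodic subset of $\R$. All its large enough elements belong to
$Q(v+\Lambda)$.
\end{fact}

The next lemma is a routine case of the Davenport--Heilbronn method.

\begin{lemma}\label{lem:shift}
Let $d\geq6$, let $\Lambda$ be rational and let $v\notin\Lambda\otimes\Q$. Then
the lengths of the gaps of $Q(v+\Lambda)$ tend to $0$.
\end{lemma}

\begin{proof}
Passing to a sublattice with an orthogonal basis, we may assume that the values
are $\sum a_j(n_j+\theta_j)^2$, with $a_j\in\Q$, $n_j\in\Z$ and
$\theta_1\notin\Q$. For large $T$ put
$$
\vartheta_j(x)=\sum_{n\in\Z}e^{\pi(ix-1/T)a_j(n+\theta_j)^2}.
$$
By Dirichlet's theorem, $a_jx/2=b/q+\beta$ with $(b,q)=1$, $q\leq\sqrt T$ and
$|\beta|\leq1/(q\sqrt T)$. Poisson summation modulo $q$ gives the classical
bound
$$
|\vartheta_j(x)|\leq C(T/q)^{1/2}(1+T|\beta|)^{-1/2}.
$$
Let $A>0$ be fixed. As $d-1>4$, this bound implies
$\int_{-A}^A|\vartheta_j|^{d-1}=O(T^{k-3/2})$.

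It also implies that $\vartheta_1=o(\sqrt T)$ uniformly for
$T^{-3/4}\leq|x|\leq A$. Otherwise, along a sequence, $b/q$ would be fixed and
non-zero and $T\beta$ would be bounded. On each residue class modulo $q$, the
terms of $\vartheta_1$ would then be a geometric sequence of ratio
$e^{4\pi ib\theta_1}\neq1$ multiplied by a sequence of bounded variation. This
would give $\vartheta_1=O(1)$.

Finally, for $|x|\leq T^{-3/4}$, Poisson summation gives
$\vartheta_j(x)=(a_j(1/T-ix))^{-1/2}(1+O(e^{-c\sqrt T}))$.

Given $\eps>0$, choose a real Schwartz function $\chi$ with $\widehat\chi$
compactly supported, $\int\chi>0$ and $\chi\leq0$ outside $[-\eps,\eps]$. The
three estimates and H\"older's inequality give
\begin{align*}
\sum_{z\in v+\Lambda}\chi(Q(z)-T)e^{-\pi Q(z)/T}
&=\frac12\int\widehat\chi(x/2)e^{-\pi ixT}\prod_j\vartheta_j(x)\,dx\\
&=(c+o(1))\,T^{k-1},
\end{align*}
where $c=\widehat\chi(0)\pi^ke^{-\pi}(a_1\cdots a_d)^{-1/2}/\Gamma(k)>0$. So
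some $Q(z)$ lies within $\eps$ of $T$.
\end{proof}

\begin{lemma}\label{lem:sub}
The set $S$ contains a subgroup of finite index of $\Lambda^*$.
\end{lemma}

\begin{proof}
The subring of $\C$ generated by $1/N$ and the numbers
$e^{2\pi i\scal{\xi,v_j}}$, $\xi\in\Lambda^*$, is finitely generated. It thus
maps onto a finite field, with $q$ elements say. For $\xi\in(q-1)\Lambda^*$, the
image of $\sigma(\xi)$ is the unit $N$.
\end{proof}

The last lemma goes back to Logan \cite{Lo}.

\begin{lemma}\label{lem:gap}
Let $\nu\neq0$ be a positive periodic measure on $\R$ with no frequency $\beta$
such that $0<|\beta|<1/\ell$. Then $\supp\nu$ has no gap longer than $\ell$.
\end{lemma}

\begin{proof}
We may take $\ell=2$. The function $K(t)=\cos^2(\pi t/2)/(1-t^2)$ is integrable
and $\widehat K$ vanishes outside $(-\frac12,\frac12)$. So $\int K\,d\nu$ is a
positive multiple of $\widehat K(0)$. Applying this to the counting measure of
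the odd integers shows that $\widehat K(0)=0$. If $\nu$ vanishes on
$(t_0-1,t_0+1)$, then $\int K(t-t_0)\,d\nu=0$ forces
$\supp\nu\subset t_0+1+2\Z$. This cannot hold for a whole interval of values of
$t_0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:periodic}}

A set whose gaps tend to $0$ contains a set whose gaps have lengths in
$[\frac12,1]$, which is strictly $2$-dense. If no dilate of $\Lambda$ is
rational, the same is true of the lattice in Lemma \ref{lem:sub}, and (a)
follows from Fact \ref{fact:irr}.

We now assume that $\Lambda$ is rational. By Lemma \ref{lem:sub} and Fact
\ref{fact:local}, $D^*$ has bounded gaps. If some $v_j$ is not in
$\Lambda\otimes\Q$, the gaps of $D$ tend to $0$ by Lemma \ref{lem:shift}, and
(a) holds after a dilation.

In the remaining case $P$ generates a rational lattice $L$, and
$L^*\subset S=S+L^*$. Let $\A=\widehat\Z\otimes\Q$ be the ring of finite adeles.
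Let $e$ be the character of $\A/\widehat\Z=\Q/\Z$ given by
$e(t)=e^{2\pi it}$, and put $\|a\|=\prod_p|a_p|_p$. Recall that
$\|a\|=1/|a|$ for a rational $a\neq0$. On $\Lambda\otimes\A$ define
$$
\psi=\sum_{j,l}\mathbf 1_{v_j-v_l+\Lambda\otimes\widehat\Z},\qquad
\psi^*(\xi)=\Bigl|\sum_je(\scal{\xi,v_j})\Bigr|^2
\mathbf 1_{\Lambda^*\otimes\widehat\Z}(\xi).
$$
Both functions are even and non-negative, and each is a positive multiple of the
Fourier transform of the other. Their supports are the closures of $P-P$ and of
$S$, which are finite unions of cosets of lattices. Put
$$
\Sigma=\Q\cap Q(\supp\psi),\qquad\Sigma^*=\Q\cap Q(\supp\psi^*).
$$
By Fact \ref{fact:local}, $\Sigma$ is discrete and periodic, it contains
$D\cup\{0\}$, and its large elements are in $D$. The same holds for $\Sigma^*$
and $D^*$.

As $d\geq5$, we can choose for each prime $p$ a primitive vector
$x_p\in\Lambda\otimes\Z_p$ with $Q(x_p)=0$. Let $x=(x_p)$ and
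$$
\mathfrak m=\max_{v\in\supp\psi}\|\scal{v,x}\|,\qquad
\mathfrak m^*=\max_{\xi\in\supp\psi^*}\|\scal{\xi,x}\| .
$$
The values of $\scal{\cdot,x}$ on each support form a finite union of sets
$a+b\widehat\Z$ with $b\in\Q$, $b\neq0$. So both maxima exist, are positive, and
are attained at invertible adeles.

Take $v\in\supp\psi$ such that $\alpha=\scal{v,x}$ is invertible and
$\|\alpha\|=\mathfrak m$. Since $x$ is isotropic, $Q(v+nx)=Q(v)+2n\alpha$. The
function
$$
H(t)=\psi\Bigl(v+\frac{t-Q(v)}{2\alpha}\,x\Bigr),\qquad t\in\A,
$$
is non-negative, non-zero, locally constant and compactly supported. Hence
$\nu=\sum_{t\in\Q}H(t)\delta_t$ is a non-zero positive periodic measure on $\R$,
and it is carried by $\Sigma$. Its frequencies are the rationals in the support
of the Fourier transform of $H$. Writing $\psi$ as the Fourier transform of a
multiple of $\psi^*$, we see that this support is contained in
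$\{\scal{\xi,x}/2\alpha:\xi\in\supp\psi^*\}$. Every non-zero frequency $\beta$
of $\nu$ thus satisfies
$$
|\beta|=\|\beta\|^{-1}\geq\frac{\mathfrak m}{2\mathfrak m^*}.
$$
By Lemma \ref{lem:gap}, the gaps of $\Sigma$ have length at most
$2\mathfrak m^*/\mathfrak m$. Exchanging $\psi$ and $\psi^*$, those of
$\Sigma^*$ have length at most $2\mathfrak m/\mathfrak m^*$.

We dilate $P$ so that both bounds become $2$. If one of these two periodic sets
has a gap shorter than $2$, then (a) holds. Otherwise
$\Sigma=\Sigma^*=2\Z$. Then $Q$ is even on $P-P$, and $0\in P$, so $L$ is an
even lattice. So is $L^*\subset S$, whence $L=L^*$. For $\xi\in S$ and
$y\in L^*$, the numbers $Q(\xi+y)$, $Q(\xi)$ and $Q(y)$ are even, so
$\scal{\xi,y}\in\Z$. Thus $S=L^*$. This means that $P$ is invariant under $L$,
and so $P=L$.\qed

\medskip

Combining Fact \ref{fact:zeros} with Theorems \ref{th:unique} and
\ref{th:periodic}, we obtain:

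\begin{corollary}\label{cor:unimod}
A sharp periodic set in dimension $d\geq9$ is a dilate of an even unimodular
lattice. In particular, $d$ is a multiple of $8$.
\end{corollary}

\section{Even unimodular lattices}\label{sec:unimod}

In this section $4$ divides $k$, and $L$ is an even unimodular lattice with
minimal squared length $2m$. Recall that $m\leq\lfloor k/12\rfloor+1$
\cite{MOS}, and that $L$ is \emph{extremal} if equality holds.

If $L$ is sharp, we fix an optimal radial $f\in\mathcal A(\sqrt{2m})$, so that
$f(0)=\widehat f(0)$, and we put $h=\widehat f-f$. Then
$$
\widehat h=-h,\qquad\int h=0,\qquad
h(x)=|f(x)|+|\widehat f(x)|\ \text{ for }|x|^2\geq2m .
$$
Also $h\neq0$, since $f$ and $\widehat f$ cannot both have compact support. We
normalize $f$ so that $\|h\|_1=1$. Let $\rho(t)\,dt$ be the image of $h(x)\,dx$
under $x\mapsto|x|^2$. For $\im\tau\geq0$ put
$$
Z(\tau)=\int_{\R^d}h(x)e^{\pi i\tau|x|^2}dx
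=\int_0^{+\infty}\rho(t)e^{\pi i\tau t}\,dt .
$$
The formula for the Fourier transform of a Gaussian gives
\begin{equation}\label{eq:Z}
Z(\tau)=-\tau^{-k}Z(-1/\tau),\qquad|Z(\tau)|\leq\min(1,|\tau|^{-k}).
\end{equation}

\subsection{Large dimensions}

The idea of bounding such a transform by the Poisson integral of its boundary
estimates is behind the asymptotic lower bound of \cite{OAI}. We only add
explicit constants.

\begin{proposition}\label{prop:large}
If $d\geq80$, then $L$ is not sharp.
\end{proposition}

\begin{proof}
Assume that it is. As $\rho\geq0$ beyond $2m$ and $\int\rho=0$, we have
$\int_0^{2m}|\rho|\geq\frac12$. By Fourier inversion,
$|\rho(t)|\leq\frac12e^{\pi yt}\int|Z(x+iy)|\,dx$. Hence
\begin{equation}\label{eq:mass}
1\leq\frac{e^{2\pi my}}{\pi y}\int_\R|Z(x+iy)|\,dx\qquad(y>0).
\end{equation}
Let $U$ be the Poisson integral of $\log_+|x|$ in the upper half-plane. By
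\eqref{eq:Z} we have $Z(i)=0$, and therefore
$$
|Z(\tau)|\leq\Bigl|\frac{\tau-i}{\tau+i}\Bigr|\,e^{-kU(\tau)} .
$$
One checks on the boundary that
$U(\tau)=\frac2\pi\im\int_0^1\operatorname{artanh}(s\tau)\,ds/s$. Thus
$$
U(iy)=\frac2\pi\sum_{j\geq0}\frac{(-1)^jy^{2j+1}}{(2j+1)^2}\quad(y\leq1),
\qquad
\frac{\partial U}{\partial x}=\frac{4xy}\pi\int_0^1\frac{s^2\,ds}{|1-s^2\tau^2|^2}.
$$

Take $y=1/\sqrt2$. The first four terms of the series show that $U_0=U(iy)$ lies
in $[0.4285,0.43]$. For $|x|\leq1$ we have $|1-s^2\tau^2|\leq1+s^2/2$, and
$\frac{4y}\pi\int_0^1s^2(1+s^2/2)^{-2}ds=0.183\ldots$ Hence
$U\geq U_0+0.09x^2$ there. For $|x|\geq1$ we have
$U\geq\max(U_0+0.09,\log|x|)$, and $e^{U_0+0.09}<1.69$. Finally,
$|\tau-i|^2/|\tau+i|^2\leq(x^2+0.086)/2.914$.

As $k\geq40$, the Cauchy--Schwarz inequality now gives
\begin{align*}
e^{kU_0}\int_\R|Z(x+iy)|\,dx
&\leq\sqrt{\frac\pi{3.6}}\,\sqrt{\frac{1/7.2+0.086}{2.914}}
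+2e^{-3.6}\Bigl(0.69+\frac{1.69}{39}\Bigr)\\
&<0.31 .
\end{align*}
Moreover $2\pi my-kU_0\leq1.65$. This follows from $m\leq4$ if $k=40$ or $44$,
and from $m\leq k/12+1$ if $k\geq48$. The right side of \eqref{eq:mass} is thus
at most $0.31\,e^{1.65}\sqrt2/\pi<0.73$, a contradiction.
\end{proof}

\subsection{Extremal lattices of small dimension}

Let $\theta(\tau)=\sum a_nq^n$, with $q=e^{2\pi i\tau}$, be the theta series of
$L$. Here $a_n$ is the number of vectors of squared length $2n$.

\begin{lemma}\label{lem:norms}
If $L$ is extremal and $d=16$ or $32\leq d\leq72$, then $a_n>0$ for all
$n\geq m$.
\end{lemma}

\begin{proof}
For $d=16$, $\theta$ is an Eisenstein series and the claim is clear. For
$d=32,40,\ldots,72$, the coefficient $a_{m+1}$ is respectively
\begin{gather*}
64757760,\quad87859200,\quad39007332000,\\
36957286800,\quad19524758400,\quad15281788354560
\end{gather*}
({\it see} \cite{MOS} or \cite[Chapter 7]{CS}). It remains to treat $n\geq m+2$.

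In these dimensions $m\geq2$ and $k/(4\pi m)<0.85$. Differentiating
$\theta(i/y)=y^k\theta(iy)$ at $y=1$ gives
$2\pi m(\theta(i)-1)\leq\frac k2\theta(i)$, so that $\theta(i)-1\leq5.7$. With
$y_0=\sqrt3/2$, it follows that
$\theta(i/y_0)\leq1+5.7e^{-4\pi(1/y_0-1)}<1.82$.

Let $\tau=x+iy$ be in the standard fundamental domain. For $n\geq m$, the
function $y^{k/2}e^{-2\pi ny}$ decreases on $[y_0,+\infty)$. Hence
$$
y^{k/2}|\theta(\tau)-1|\leq y_0^{k/2}\theta(iy_0)\leq1.82\,(4/3)^{k/4}<24.3 .
$$
We also have $y\leq|c\tau+c'|^2$ for all integers $c\geq1$ and $c'$. The
Eisenstein series $E_k$ thus satisfies
$$
y^{k/2}|E_k(\tau)-1|\leq\sum_{c\geq1}\sum_{c'\in\Z}\frac{y^4}{|c\tau+c'|^8}
\leq\zeta(7)(y^{-4}+y^{-3})<3.4 .
$$
By modular invariance, $y^{k/2}|\theta-E_k|<28$ on the whole half-plane. Taking
$y=k/(4\pi n)$, the $n$-th coefficient of $\theta-E_k$ is at most
$28(4\pi en/k)^{k/2}$ in modulus. By Stirling's formula, that of $E_k$ is at
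least
$$
\frac{(2\pi)^kn^{k-1}}{\zeta(k)(k-1)!}\geq
\frac{0.39\sqrt k}n\Bigl(\frac{2\pi en}k\Bigr)^k .
$$
So $a_n>0$ as soon as $0.39\sqrt k\,n^{-1}(\pi en/k)^{k/2}>28$. This expression
increases with $n$. At $n=m+2$ it exceeds $160$, $90$, $380$, $150$, $44$ and
$220$ respectively in our six dimensions.
\end{proof}

\begin{lemma}\label{lem:schwartz}
If $L$ is sharp and $d\geq16$, then $f$ is a Schwartz function.
\end{lemma}

\begin{proof}
Put $M_\nu(y)=\int|\rho(t)|(\pi t)^\nu e^{-\pi yt}dt$. It is enough to show that
$M_\nu(0)<\infty$ for every integer $\nu\geq0$, for then $f$ and $\widehat f$
have moments of all orders. We have $|Z^{(\nu)}(\tau)|\leq M_\nu(\im\tau)$.
Since $\rho$ is eventually non-negative, we also have
$M_\nu(y)\leq|Z^{(\nu)}(iy)|+O(1)$.

All large even integers belong to $D=D^*$, so $\rho$ vanishes at them. By
Poisson's formula,
\begin{equation}\label{eq:poisson}
\sum_{j\in\Z}Z(\tau+j)=2\sum_n\rho(2n)e^{2\pi in\tau}
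\end{equation}
is a trigonometric polynomial.

Let $\nu\geq1$ and assume that the moments of order less than $\nu$ are finite.
For $0<y\leq1$ we then have $M_\nu(y)=O(y^{-1})$ and
$M_{\nu+1}(y)=O(y^{-2})$. Differentiating \eqref{eq:Z} gives, for $j\neq0$,
$$
Z^{(\nu)}(j+iy)=-(j+iy)^{-k-2\nu}Z^{(\nu)}\Bigl(\frac{-1}{j+iy}\Bigr)+O(|j|^{-k}).
$$
For $j=1$, we have $-1/(1+iy)=-1+iy+O(y^2)$, with imaginary part at least $y/2$.
Therefore
$$
Z^{(\nu)}(1+iy)+Z^{(\nu)}(-1+iy)=O(1).
$$
The terms $j=\pm1$ thus cancel up to $O(1)$ when \eqref{eq:poisson} is
differentiated $\nu$ times, and we are left with
$$
M_\nu(y)\leq C+\sum_{|j|\geq2}|j|^{-k-2\nu}M_\nu(y/2j^2).
$$
For $\eps>0$, the number $W_\eps=\sup_{0<y\leq1}\frac y{y+\eps}M_\nu(y)$ is
finite, and
$$
W_\eps\leq C+2W_\eps\sum_{|j|\geq2}|j|^{2-k-2\nu}\leq C+\tfrac12W_\eps .
$$
Letting $\eps\to0$ shows that $M_\nu$ is bounded.
\end{proof}

\subsection{A summation formula}

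The threshold $k/8$ below also appears in the eigenfunctions constructed by
Feigenbaum, Grabner and Hardin \cite{FGH}. The use of a Wronskian is standard
for quasimodular forms ({\it see} \cite{Pe}).

\begin{proposition}\label{prop:formula}
There are sequences $(\alpha_n)$ and $(\beta_n)$ with $\alpha_0\neq0$,
$\alpha_n=0$ for $0<n<k/8$ and $\beta_n=0$ for $n\leq k/8$, such that every
radial Schwartz function satisfies
\begin{equation}\label{eq:formula}
\sum_{n\geq0}\Bigl(3\alpha_n(F+F^*)(2n)+\beta_n(F+F^*)'(2n)\Bigr)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $g_0,g_1,g_2$ be modular forms for $SL_2(\Z)$ of weights $k+2$, $k$ and
$k-2$. Such triples form a space of dimension $k/4+1$. Put
$$
\varphi=g_0+g_1E_2+g_2E_2^2=\sum\beta_nq^n,\qquad
\varphi_1=g_1+2g_2E_2=\sum\alpha_nq^n .
$$
The required vanishing of coefficients amounts to
$\lfloor k/8\rfloor+\lceil k/8\rceil=k/4$ linear conditions, so a non-zero
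triple satisfies it.

Recall that $E_2(-1/\tau)=\tau^2E_2(\tau)+c\tau$ with $c=6/(\pi i)$. Let
$$
\Phi=2\tau\varphi+c\varphi_1,\qquad\Psi=\tau^2\varphi+c\tau\varphi_1+c^2g_2 .
$$
In weight $k$, the substitution $\tau\mapsto-1/\tau$ sends
$(\varphi,\Phi,\Psi)$ to $(\Psi,-\Phi,\varphi)$, and $\tau\mapsto\tau+1$ sends
it to $(\varphi,\Phi+2\varphi,\Psi+\Phi+\varphi)$. This is the irreducible
three-dimensional representation of $SL_2(\Z)$, of determinant $1$. The three
functions are not all zero, so they are linearly independent. Their Wronskian is
thus a non-zero modular form of weight $3k+6$, and it vanishes at infinity to
order at most $k/4+\frac12$. If $\alpha_0$ were zero, the columns of $\varphi$
and $\Phi$ would make this order at least
$(\lfloor k/8\rfloor+1)+\lceil k/8\rceil=k/4+1$. So $\alpha_0\neq0$.

For $F(t)=e^{\pi i\tau t}$ we have $F^*(t)=\tau^{-k}e^{-\pi it/\tau}$, and the
left side of \eqref{eq:formula} equals
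$\frac{\pi i}2\bigl(\Phi(\tau)+\tau^{-k}\Phi(-1/\tau)\bigr)=0$. These Gaussians
span a dense subspace of the radial Schwartz functions
\cite[Lemma 2.2]{CKMRV2}, and the coefficients grow polynomially. This proves
\eqref{eq:formula}.
\end{proof}

\begin{example}
For $d=8$ we get $\varphi=E_2E_4-E_6=720q+\cdots$ and $\varphi_1=E_4$. If $f$ is
the optimal function of \cite{Vi}, normalized by $f(0)=1$, then
\eqref{eq:formula} reduces to $6+720F'(2)=0$. The simple zero at the minimal
distance is what avoids a contradiction.
\end{example}

We can now prove the result announced in the introduction.

\begin{theorem}\label{th:main}
Let $d\geq9$ and let $P\subset\R^d$ be a sharp periodic set. Then $d=24$ and $P$
is similar to the Leech lattice.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:unimod} and Proposition \ref{prop:large}, we may assume
that $P$ is an even unimodular lattice $L$ with $d\leq72$. Extremal lattices
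exist in all these dimensions \cite{CS,Ne} and $L$ is a densest packing, so $L$
is extremal. If $d=24$, it is the Leech lattice \cite{CS}.

If $d\neq24$, then $m=\lfloor k/12\rfloor+1\leq k/8$. By Lemma \ref{lem:norms}
and Fact \ref{fact:zeros}, $F+F^*$ vanishes at $2n$ for all $n\geq k/8$, and its
derivative vanishes there for all $n>k/8$. Lemma \ref{lem:schwartz} allows us to
apply \eqref{eq:formula}, which becomes $6\alpha_0f(0)=0$. This is impossible.
\end{proof}

\begin{corollary}
If $d\notin\{1,2,8,24\}$, the Cohn--Elkies bound is strictly larger than the
density of the densest lattice packing of $\R^d$.
\end{corollary}

\begin{proof}
A densest lattice exists, so for $d\geq9$ this follows from Theorem
\ref{th:main}. For $3\leq d\leq7$ the densest lattices are known \cite{CS}, and
Li \cite{Li} proved that the bound exceeds their density.
\end{proof}

\section{Conclusion}

With \cite{CDV,Li}, Theorem \ref{th:main} proves the sharpness conjecture for
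periodic packings in all dimensions except $7$, and for lattices in all
dimensions. Two cases are out of reach of our argument.

--- Periodic packings come arbitrarily close to the optimal density, but they
are not known to attain it. We have thus not shown that the bound exceeds the
optimal density. Theorem \ref{th:unique} does not involve periodicity, so the
missing part is geometric.

\medskip\noindent{\bf Question 1.}
{\sl Does some form of Theorem \ref{th:periodic} hold for the distances and the
diffraction spectrum of a non-periodic densest packing?}

\medskip

--- The proof of Theorem \ref{th:unique} uses four derivatives of $F$, and
integrability provides them only for $d\geq9$. By \cite{Li}, a sharp packing in
dimension $7$ would have to be denser than $E_7$.

\medskip\noindent{\bf Question 2.}
{\sl Does Theorem \ref{th:unique} hold for $d=7$?}

\end{document}
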